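\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dist}{\operatorname{dist}}

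\begin{document}

\title[harmonic measure in variable curvature]{Singularity of harmonic measure for finitely supported random walks in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random walk on the fundamental group of a closed negatively curved manifold gives a harmonic measure on the sphere at infinity. The singularity conjecture predicts that for a finitely supported walk this measure is singular with respect to the Patterson-Sullivan measure. Recent proofs of the conjecture concern constant curvature. We prove it for every smooth negatively curved metric in dimension at least three, provided that the group is cubulated or is isomorphic to a real hyperbolic lattice. This covers all closed negatively curved $3$-manifolds, and all negatively curved metrics on the manifolds of Gromov-Thurston and of Ontaneda.
\end{abstract}

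\maketitle

\section{Introduction}\label{Intro}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature and dimension $n=d+1\geqslant 3$. Let $X$ be its universal cover, $\Gamma$ its fundamental group, and $o\in X$ a base-point. The orbit $\Gamma o$ grows at some exponential rate $\delta>0$, and its distribution at infinity is described by the Patterson-Sullivan measure on the sphere $\partial X$. In constant curvature this is Lebesgue measure.

A probability distribution $\mu$ on $\Gamma$ is \emph{admissible} if its support generates $\Gamma$ as a semigroup. The random walk with steps $\mu$ then converges almost surely to a point of $\partial X$, whose law $\nu$ is the harmonic measure. For finitely supported $\mu$, the entropy $h(\mu)$ of the walk and its drift $\ell(\mu)$ in $X$ satisfy Guivarc'h's inequality $h(\mu)\leqslant\delta\,\ell(\mu)$. The singularity conjecture asserts that $\nu$ never belongs to the Patterson-Sullivan class, or equivalently that the inequality is always strict.

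A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Our main result is the following.

\begin{theorem}\label{singular}
Suppose that $\Gamma$ is cubulated, or is isomorphic to a cocompact lattice of a real hyperbolic space. Then for every finitely supported admissible distribution $\mu$ on $\Gamma$, the harmonic measure $\nu$ is singular with respect to the Patterson-Sullivan measure of $X$, and $h(\mu)<\delta\,\ell(\mu)$.
\end{theorem}

The hypothesis concerns only the abstract group. The metric need not be pinched, generic or analytic. By geometrization, the theorem applies to every closed negatively curved $3$-manifold. By \cite{Gir} and \cite{Laf-Ruf}, it applies to the Gromov-Thurston manifolds and to the strict hyperbolizations on which Ontaneda constructed negatively curved metrics. What we use about $\Gamma$ is that it carries a \emph{wall measure}, in the sense of Definition~\ref{wall}.

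Most of the work goes into a statement about the kernel
\[
\Theta(\xi,\eta)=e^{2\delta(\xi\mid\eta)},
\]
where $(\xi\mid\eta)$ is the Gromov product based at $o$. This statement needs no hypothesis on $\Gamma$.

\begin{theorem}\label{oscillation}
Let $B\subset\partial X$ be open and non-empty, and let $Y\subset\partial X\setminus B$ be compact. The uniform closure on $Y$ of the complex span of the functions $\Theta(\xi,\cdot)$, $\xi\in B$, contains a bounded sequence with the following property: for every $D\subset Y$ of positive visual measure, no subsequence converges in $L^2(D)$.
\end{theorem}

If $\nu$ were in the Patterson-Sullivan class, the kernel $\Theta$ would factor through the places where the walk crosses a wall. There are too few such places to produce this sequence.

\subsection{Earlier work:}
Singularity was first obtained from cusps, by Guivarc'h and Le~Jan \cite{Gui-LeJ} for non-compact hyperbolic surfaces. Gadre \cite{Gad} proved it for mapping class groups, where Dehn twists take the place of parabolic elements. Kaimanovich and Le~Prince \cite{Kai-LeP} formulated the conjecture for matrix groups. See Kim and Zimmer \cite{Kim-Zim} for the question in terms of Patterson-Sullivan measures, and for many groups that are not convex cocompact. For cocompact actions, Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM} showed that non-singularity amounts to a rough similarity between the Green metric and the given metric. Gou\"ezel, Math\'eus and Maucourant \cite{GMM} excluded this for word metrics on hyperbolic groups that are not virtually free.

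The case of cocompact Fuchsian groups was settled in 2026 by Kosenko and Tiozzo \cite{Kos-Tio} and by B\'enard \cite{Ben}. Bogachev \cite{Bog} obtained results for hyperbolic lattices in higher dimensions, including all cocompact Kleinian groups. Kosenko and Tiozzo compare the Na\"im current of the walk with the Liouville current. Section~\ref{Walls} is a comparison of the same kind, and we claim no priority for it in constant curvature. There $\Theta$ is given by an explicit formula, whereas in variable curvature it is only a H\"older function. The main new ingredient is Theorem~\ref{oscillation}. The related comparison of the Patterson-Sullivan and visual measures is Katok's entropy conjecture, which is the subject of the recent preprint \cite{OAI}. We do not use that result.

Several ideas are borrowed from smooth dynamics. We use a version of the non-uniform normal forms of Kalinin-Sadovskaya \cite{Kal-Sad} and Melnick \cite{Mel}. The jets of one invariant foliation along a leaf of the other are higher order analogs of the templates of Tsujii-Zhang \cite{Tsu-Zha} and Eskin-Potrie-Zhang \cite{EPZ}. The study of a contact Anosov flow through a transitive Lie algebra of symmetries follows Benoist, Foulon and Labourie \cite{BFL}. Unlike them, we do not assume that the foliations are smooth, and our Lie algebra may be infinite dimensional.

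\subsection{Outline of the paper:}
Sections~\ref{Prelim} and~\ref{Random} contain background on the geodesic flow and on random walks. In Section~\ref{Walls}, we reduce Theorem~\ref{singular} to Theorem~\ref{oscillation}. In Section~\ref{Symmetric}, we prove Theorem~\ref{oscillation} for locally symmetric metrics and describe the plan in general. In Section~\ref{Normal}, we construct coordinates along a typical leaf. In Section~\ref{Relations}, we use them to attach a transitive Lie algebra to the flow. In Section~\ref{Kernel}, we show that this Lie algebra produces functions in the closed span of the kernel. Sections~\ref{Infinite} and~\ref{Finite} go through the possible Lie algebras, and Section~\ref{Conclusion} finishes the proofs.

\section{Preliminaries on the geodesic flow}\label{Prelim}

\subsection{The space of geodesics:}
Let $\varphi_t$ be the geodesic flow on $SX$ or $SM$, and $\alpha$ its contact form. The space $\cG$ of oriented geodesics of $X$ is a smooth $2d$-manifold, with a symplectic form $\omega$ that pulls back to $d\alpha$. Topologically, $\cG$ is the set of pairs $(\xi,\eta)$ of distinct points of $\partial X$. It is homotopy equivalent to the Lagrangian $d$-sphere $\Sigma$ of geodesics through $o$, so it is simply connected.

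The geodesics starting at $\xi$ form the \emph{unstable leaf} $L(\xi)$, and those ending at $\eta$ form the \emph{stable leaf} $L'(\eta)$. These give two transverse H\"older foliations with uniformly smooth Lagrangian leaves. We denote their tangent bundles by $E^u$ and $E^s$, and note that $E^u|_\Sigma\cong T\Sigma$. The flip $\iota(\xi,\eta)=(\eta,\xi)$ is smooth, exchanges the foliations, and satisfies $\iota^*\omega=-\omega$.

By absolute continuity, the identification $L(\xi)=\partial X\setminus\{\xi\}$ takes the Lebesgue class to the visual class, and the Lebesgue class on $\cG$ is the square of the visual class. On $\cG$ and its leaves, ``almost every'' refers to these classes. The action of $\Gamma$ on $\cG$ is ergodic.

A loop in $\cG$ made of four paths in leaves, with corners $(\xi,\eta)$, $(\xi',\eta)$, $(\xi',\eta')$, $(\xi,\eta')$, lifts to a path in $SX$ tangent to $\ker\alpha$. The ends of the lift differ by a flow time. Computing this time with Stokes' theorem and with Busemann functions shows that the loop bounds the symplectic area
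\begin{equation}\label{area}
\pm2\bigl[(\xi\mid\eta)+(\xi'\mid\eta')-(\xi\mid\eta')-(\xi'\mid\eta)\bigr].
\end{equation}

We use the following theorem of Benoist-Foulon-Labourie \cite{BFL} and Besson-Courtois-Gallot \cite{BCG}.

\begin{theorem}\label{smooth-splitting}
If $E^u$ and $E^s$ are $C^\infty$, then $M$ is locally symmetric.
\end{theorem}

\subsection{Norms along a geodesic:}
Choose small transversals to the flow through the vectors of $SX$, smoothly and equivariantly. Given $v\in\cG$, fix a unit vector tangent to it. The transversal through its image under $\varphi_t$ is a chart of $\cG$ about $v$. Distances and norms computed in this chart are said to be taken \emph{at time $t$}. If no time is mentioned, it is $0$. There are constants $c,C>0$ such that the transition from time $0$ to time $t$ has $C^m$ norm $O(e^{Cm|t|})$, and distances along the unstable leaf of $v$ are multiplied by $O(e^{-ct})$ at time $-t<0$. The symmetric statement holds for the stable leaf.

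A \emph{natural bundle} is a vector bundle built from $T\cG$ and the trivial bundle by linear algebra and by taking jets. Vector fields act on its sections by the Lie derivative, and it gives a smooth linear cocycle over the flow on $SM$. Affine connections are sections of a natural bundle, since they are splittings of $J^1T\cG\to T\cG$.

\begin{lemma}\label{regularity}
Let $T$ be a measurable $\Gamma$-invariant section of a natural bundle. Suppose that on almost every stable leaf and almost every unstable leaf, $T$ agrees almost everywhere with a smooth section. Then $T$ agrees almost everywhere with a smooth section on $\cG$.
\end{lemma}

\begin{proof}
For $u\in SM$ let $b_k(u)$ be the $C^k$ norm of $T$ on the unit unstable ball about $u$. By the chain rule,
\[
b_k(\varphi_tu)\leqslant C_ke^{(C'-ck)t}\,b_k(u)+C_{k,t}\,b_{k-1}(u),
\]
with $C'$ independent of $k$. Take $k$ large, and then $t$ such that the first coefficient is at most $1/4$. By Arzel\`a-Ascoli, the second term is at most $b_k(u)/4$ plus a constant times the maximum of $|T|$ on any sufficiently dense subset of the ball. Finitely many generically chosen local weak stable leaves meet every unit unstable ball in such a subset, and $T$ is bounded on them. Hence $b_k\circ\varphi_t\leqslant b_k/2+\text{const}$ almost everywhere, and by recurrence $b_k$ is essentially bounded.

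The same holds along stable leaves. By the local product structure $T$ has a continuous version, which is then uniformly smooth along all leaves of both foliations. Such a section is smooth by Journ\'e's lemma \cite{Jou}.
\end{proof}

\section{Random walks}\label{Random}

Let $\mu$ be finitely supported and admissible. The Green distance $d_\mu(g,g')$ is minus the logarithm of the probability that the walk started at $g$ visits $g'$. By Ancona's theorem \cite{Anc}, the Martin kernel
\[
K(g,\eta)=\lim_{g'o\to\eta}\exp\bigl(d_\mu(1,g')-d_\mu(g,g')\bigr)
\]
exists, is continuous on $\partial X$, and is the density of $g\nu$ with respect to $\nu$. The following is due to \cite{BHM} for symmetric $\mu$. See \cite[Theorem 1.2]{GMM} for the general case.

\begin{theorem}\label{Green}
The measure $\nu$ is equivalent to the Patterson-Sullivan measure if and only if $h(\mu)=\delta\,\ell(\mu)$, and this holds if and only if $d_\mu(1,g)-\delta\dist(o,go)$ is bounded.
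\end{theorem}

Both measures are ergodic, so they are either equivalent or mutually singular.

\begin{lemma}\label{Martin}
If the two measures are equivalent, there is a continuous positive function $\phi$ on $\partial X$ such that
\begin{equation}\label{Martin-formula}
K(g,\eta)=e^{2\delta(go\mid\eta)-\delta\dist(o,go)}\,\frac{\phi(g^{-1}\eta)}{\phi(\eta)}.
\end{equation}
\end{lemma}

\begin{proof}
The expression $\dist(o,go)-2(go\mid\eta)$ is the Busemann cocycle. By Theorem~\ref{Green}, adding $\delta$ times this cocycle to $\log K$ gives a bounded continuous cocycle. The action on $\partial X$ is minimal, so by the Gottschalk-Hedlund theorem it is the coboundary of a continuous function.
\end{proof}

\section{The mass transport setup}\label{Walls}

\begin{definition}\label{wall}
A \emph{wall} is a pair $(A,B)$ of disjoint non-empty open subsets of $\partial X$. Its \emph{edge} is $Z=\partial X\setminus(A\cup B)$, and its \emph{hull} is the union of the geodesics with both ends in $Z$. A \emph{wall measure} is a non-zero $\Gamma$-invariant Borel measure on the set of walls, such that the walls whose hull meets any given ball of $X$ have finite measure.
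\end{definition}

The Borel structure comes from the Hausdorff topology on the complements of $A$ and $B$. The hull is non-empty because one point does not separate a sphere. By the stability of quasi-geodesics, the existence of a wall measure depends only on $\Gamma$.

\begin{lemma}\label{examples}
The groups in Theorem~\ref{singular} carry wall measures.
\end{lemma}

\begin{proof}
For a real hyperbolic lattice, take the invariant measure on co-oriented totally geodesic hyperplanes, with $A$ and $B$ the two complementary round discs. For a cubulated group, choose a hyperplane of the cube complex such that both half-spaces contain points arbitrarily far from it. Let $A$ and $B$ be the complements of the limit sets of the two half-spaces. The edge is the limit set of the hyperplane. The translates of the hyperplane are convex and locally finite, so the counting measure on them is a wall measure.
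\end{proof}

\begin{proposition}\label{reduction}
Assume Theorem~\ref{oscillation}, and suppose that $\Gamma$ carries a wall measure $\kappa$. Then for every finitely supported admissible $\mu$, the measure $\nu$ is singular with respect to the Patterson-Sullivan measure.
\end{proposition}

\begin{proof}
Suppose not, so that \eqref{Martin-formula} holds.

\emph{Step 1: crossing a wall.} Fix a large $R$. Given a wall, let $W$ be the set of $g\in\Gamma$ with $go$ within distance $R$ of the hull. If $g\notin W$, then seen from $go$ the edge lies in a small round cap. The complement of the cap is connected, so it lies in $A$ or in $B$. Say accordingly that $g$ has type $A$ or type $B$. If $R$ is large in terms of $X$ and $\mu$, two elements outside $W$ that differ by one step of the walk have the same type, since the complements of their caps intersect. Elements close to a point of $A$ have type $A$, and similarly for $B$.

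So a sample path that starts at an element $g$ of type $B$ and converges into $A$ must visit $W$. Conditioning on the first visit gives
\begin{equation}\label{cut}
K(g,\eta)=\sum_{g'\in W}a_{g'}K(g',\eta),\qquad a_{g'}\geqslant0,
\end{equation}
for $\nu$-almost every $\eta\in A$. The set $Wo$ accumulates only on $Z$. Hence \eqref{Martin-formula} gives
\begin{equation}\label{Harnack}
K(g',\eta)\asymp e^{-\delta\dist(o,g'o)}
\end{equation}
uniformly for $g'\in W$ and $\eta$ in a compact subset of $A$. So the series \eqref{cut} converges locally uniformly on $A$, and since $\nu$ has full support the identity holds on all of $A$.

\emph{Step 2: a Hilbert space.} For a constant $C_0$ and $g\in W$, put
\[
D_g=\bigl\{\eta\in A: K(g',\eta)\leqslant C_0\,e^{-\delta\dist(go,g'o)}K(g,\eta)\text{ for all }g'\in W\bigr\}.
\]
The walls with $1\in W$ have positive finite measure. By \eqref{Harnack}, we can fix $C_0$ so that $D_1$ has non-empty interior for a positive measure set of them. Let $\sigma_g$ be the visual probability measure from $go$, and let
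\[
\cH=\bigoplus_{g\in W}L^2(D_g,\sigma_g),
\]
with coordinate projections $Q_g$. To a bounded Borel function $f$ on $A$, associate the vector $[f]$ whose $g$-th coordinate is $f/K(g,\cdot)$. The vectors $u_{g'}=[K(g',\cdot)]$, $g'\in W$, satisfy
\begin{equation}\label{decay}
\|Q_gu_{g'}\|\leqslant C_0\,e^{-\delta\dist(go,g'o)},
\end{equation}
and the right hand side is square summable in either variable. As $K(g',\cdot)$ is bounded away from zero, $[f]$ lies in $\cH$ for every bounded $f$, and bounded pointwise convergence of functions implies convergence in $\cH$.

Let $E\subset\cH$ be the closed span of the $u_{g'}$. By \eqref{cut} it contains $[K(g,\cdot)]$ for every $g$ of type $B$. Let $go$ tend to $\xi\in B$, along a sequence for which $g^{-1}o$ converges. Then $g^{-1}$ converges to a constant map uniformly on $\overline A$. By \eqref{Martin-formula} we obtain
\begin{equation}\label{inE}
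[\Theta(\xi,\cdot)/\phi]\in E\qquad\text{for all }\xi\in B.
\end{equation}

\emph{Step 3: counting dimensions.} Consider the densely defined operator $\ell^2(W)\to\cH$ that sends the basis vector $e_{g'}$ to $u_{g'}$. By \eqref{decay}, its adjoint is defined on each summand of $\cH$, so the operator is closable. The polar decomposition of its closure gives a partial isometry $U$ with range $E$. Put $m(g',g)=\|Q_gUe_{g'}\|^2$ for $g,g'\in W$, and $m=0$ otherwise.

The ratios $K(g',\cdot)/K(g,\cdot)$ are equivariant, so $m$ is unchanged when the wall, $g$ and $g'$ are translated together. The invariance of $\kappa$ gives the mass transport identity (compare \cite{BLPS})
\[
\int\sum_{g'}m(g',1)\,d\kappa=\int\sum_g m(1,g)\,d\kappa\leqslant\kappa\{1\in W\}<\infty .
\]
Thus $Q_1U$ is a Hilbert-Schmidt operator for almost every wall with $1\in W$. In particular, $Q_1$ is compact on $E$.

Choose such a wall for which $D_1$ has interior, and let $f_j$ be the sequence given by Theorem~\ref{oscillation} for $B$ and $Y=\overline A$. By \eqref{inE}, the vectors $[f_j/\phi]$ form a bounded sequence in $E$. Their images under $Q_1$ are the functions $f_j/\phi$ on $D_1$, which have no convergent subsequence. This is a contradiction.
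\end{proof}

\section{The locally symmetric example}\label{Symmetric}

Let $\xi\in\partial X$, let $B$ be an open neighborhood of $\xi$, and let $Y$ be a compact set disjoint from $B$. Write $\cS=\cS(\xi,B,Y)$ for the uniform closure on $Y$ of the complex span of the functions $\Theta(\xi',\cdot)/\Theta(\xi,\cdot)$, $\xi'\in B$. We regard $Y$ as a subset of $L(\xi)$.

\begin{definition}
The point $\xi$ is \emph{oscillating} if there are a diffeomorphism $L(\xi)\cong\R^d$, a non-constant real polynomial $q$ and a non-zero polynomial $b$ with the following property. For all $B$ and $Y$, there are functions $f_\tau\in\cS$ with $e^{-i\tau q}f_\tau\to b$ uniformly on $Y$ as $\tau\to\infty$.
\end{definition}

\begin{lemma}\label{one-point}
If there is an oscillating point, then Theorem~\ref{oscillation} holds for $M$.
\end{lemma}

\begin{proof}
The set of oscillating points is $\Gamma$-invariant, so it meets every non-empty open $B$. The push-forward of Lebesgue measure by $q$ is absolutely continuous. By the Riemann-Lebesgue lemma, the functions $\Theta(\xi,\cdot)f_\tau$ tend to zero weakly in $L^2(D)$. Their norms do not tend to zero, because $b\neq0$ almost everywhere.
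\end{proof}

\begin{lemma}\label{symmetric-case}
If $M$ is locally symmetric, every point of $\partial X$ is oscillating.
\end{lemma}

\begin{proof}
Fix $\eta\neq\xi$. Let $\overline N$ and $N$ be the horospherical groups fixing $\xi$ and $\eta$, and identify $L(\xi)$ with $\overline N\eta$. Let $2\rho_N$ be the sum of the roots in $N$. For $\xi'=u\xi$ and $\eta'=\bar u\eta$ with $u\in N$, $\bar u\in\overline N$, we have
\[
\frac{\Theta(\xi',\eta')\Theta(\xi,\eta)}{\Theta(\xi',\eta)\Theta(\xi,\eta')}=a(u^{-1}\bar u)^{-2\rho_N},
\]
where $a$ is the split torus component in the open Bruhat cell. The derivatives of this function in $u$ at $u=1$ are polynomials on $\overline N$, and they lie in $\cS$. The pairing that they define between the enveloping algebras of $N$ and $\overline N$ is the contravariant form of the scalar generalized Verma module with highest weight $-2\rho_N$.

Such a module is irreducible if its highest weight plus $\rho$ pairs with no coroot of $N$ to give a positive integer \cite[Theorem 9.12]{Hum}. Here $\rho-2\rho_N=-w\rho$, with $w$ the longest Weyl element of the Levi factor, so all these pairings are negative. Hence the form is non-degenerate and $\cS$ contains all polynomials. So $\cS$ contains every continuous function on $Y$.
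\end{proof}

\subsection{General metrics:}
In general we cannot differentiate $\Theta$ in $\xi'$. However, by \eqref{area}, $\Theta(\xi',\cdot)$ depends smoothly on the Lagrangian submanifold $L(\xi')$. The roughness lies in the way this submanifold depends on $\xi'$, and it works in our favor. If the jets of the leaves satisfy few relations, then an identity that holds for all leaves near $L(\xi)$ must hold for many other deformations of $L(\xi)$. The deformations that are allowed form a Lie algebra. When it is large we obtain oscillating functions directly. Otherwise it gives smooth invariant structures on $\cG$, and these force $M$ to be locally symmetric.

\section{Normal forms along a leaf}\label{Normal}

A point of $\cG$ is \emph{typical} if it lies in a set of full measure on which all the almost everywhere statements below hold. We take this set invariant under $\Gamma$ and $\iota$, and such that almost every point of either leaf through a typical point is typical. In this section $v=(\xi,\eta_0)$ is typical, $L=L(\xi)$ and $L'=L'(\eta_0)$.

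\subsection{Weights:}
Let $R_v$ be the algebra of Taylor series of functions at $v$. A series is \emph{homogeneous of weight $\lambda$} if each of its jets has norm at most $e^{\lambda t+o(|t|)}$ at time $-t$, as $t\to\pm\infty$. By Oseledets' theorem for the jet bundles, every series is uniquely a formally convergent sum of homogeneous ones. Weights add under products and Poisson brackets.

Choose homogeneous series whose differentials form a symplectic basis. In these coordinates $\omega$ is invariant under the dilations defined by the weights, and Moser's proof of the Darboux theorem commutes with these dilations. So there are homogeneous formal coordinates $x_i,y_i$, of weights $\lambda_i\geqslant c$ and $-\lambda_i$, with $\omega=\sum dx_i\wedge dy_i$. The rescaled coordinates
\[
x_i^t=e^{-\lambda_it}x_i,\qquad y_i^t=e^{\lambda_it}y_i
\]
have jets of size $e^{o(|t|)}$ at time $-t$. Since they are symplectic, the same is true of the inverse chart. Write $X_H=\sum(H_{y_i}\partial_{x_i}-H_{x_i}\partial_{y_i})$, and put
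\[
\Delta_v=\sum\lambda_ix_iy_i .
\]
The coordinates trivialize every natural bundle. The Oseledets decomposition of the jets of its sections is therefore the eigenspace decomposition of the Lie derivative along $X_{\Delta_v}$. We extend the words homogeneous and weight to such formal sections.

\subsection{Extension along the leaf:}
A \emph{germ along $L$} is a smooth section defined near $L$, modulo sections that vanish to infinite order along $L$. Let $U_t\subset L$ be the ball about $v$ of radius $e^{-ct/2}$ at time $-t$. Every compact subset of $L$ lies in $U_t$ for large $t$. For a formal section $f$, let $f_{t,k}$ be its Taylor polynomial of degree $k$ in the chart at time $-t$.

\begin{lemma}\label{extension}
A homogeneous formal section $f$ is the Taylor series of a unique germ along $L$, also written $f$, with the following property. Given $m$ and $a$, for all large $k$ the $m$-jet of $f-f_{t,k}$ on $U_t$ has norm $O(e^{-at})$ at time $-t$. The extension commutes with products and derivatives.
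\end{lemma}

\begin{proof}
Let $\lambda$ be the weight. For $s\leqslant s'\leqslant s+1$, the difference $f_{s',k}-f_{s,k}$ vanishes to order $k+1$ at $v$, and has $C^{k+1}$ norm $O(e^{(|\lambda|+1)s})$ at time $-s$. If $s\geqslant t$, the radius of $U_t$ at time $-s$ is $O(e^{-cs/2})$. So the $m$-jet of the difference on $U_t$ has norm
\[
O\bigl(\exp(C_ms-(k+1-m)cs/2)\bigr)
\]
at time $-t$, with $C_m$ independent of $k$. For large $k$ we can sum over $s$. The same estimate shows that the limit does not depend on $k$. The limiting jets along $L$ are realized by a smooth section, by Borel's lemma. Uniqueness follows by letting $t\to\infty$ with $a$ large, and the last assertion follows from uniqueness.
\end{proof}

Fix a small $\theta>0$. Suppose that $w$ is within distance $\epsilon$ of a fixed compact subset of $L$, and that $\theta\log(1/\epsilon)\leqslant t\leqslant2\theta\log(1/\epsilon)$. Then $w$ is at distance $O(e^{-ct})$ from $v$ at time $-t$. Expanding transversally to $L$ to order $m$ leaves an error $O(e^{C'mt}\epsilon^m)$, which is $O(\epsilon^{m/2})$ for large $m$. So for every $N$ and all large $k$,
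\begin{equation}\label{local}
f(w)=f_{t,k}(w)+O(\epsilon^N).
\end{equation}

Extend the coordinates $x,y$ along $L$, and in the same way along $L'$. Choose smooth functions near $L\cup L'$ that represent both extensions. They are Darboux coordinates up to errors that vanish to infinite order on $L\cup L'$. By Lemma~\ref{extension}, the chart $(x^t,y^t)$ and its inverse have jets of size $e^{o(t)}$ at all points of $U_t$. Letting $t\to\infty$ shows that $y=0$ on $L$ and that $x:L\to\R^d$ is a diffeomorphism. Similarly $x=0$ on $L'$.

Call a germ along $L$ \emph{polynomial} if its components lie in $\R[x][[y]]$. We write $\cP_L$ for the polynomial germs of the bundle under discussion. A homogeneous section involves only finitely many monomials of each degree in $y$, so its extension is polynomial. A polynomial germ is determined by its Taylor series at any point of $L$.

\begin{lemma}\label{polynomial}
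The space $\cP_L$ does not depend on the typical point $v\in L$.
\end{lemma}

\begin{proof}
Let $f$ be homogeneous of weight $\lambda$ at another typical point of $L$. At a fixed point of $L$, each jet of $f$ has size at most $e^{\lambda t+o(t)}$ at time $-t$, and so also in the chart $(x^t,y^t)$ of $v$. Hence the components of $\partial_x^a\partial_y^bf$ at this point are $O(\exp(C'+\sum\lambda_ib_i-\sum\lambda_ia_i)t)$, with $C'$ independent of $a$ and $b$. They vanish when $|a|$ is large in terms of $b$, so $f$ is polynomial at $v$. To any finite order along $L$, a germ that is polynomial at the other point is a finite sum of such $f$.
\end{proof}

\subsection{Nearby leaves:}
For $\xi'$ near $\xi$, let $\epsilon=\epsilon(\xi')$ be the distance from $v$ to $(\xi',\eta_0)$. Over a fixed ball of $\R^d$, the leaf $L(\xi')$ is a graph $y=y(\xi',x)$ with uniformly bounded derivatives, and $|y|$ lies between two fixed positive powers of $\epsilon$. The Taylor series of the graph at $x=0$ is the gradient of a series
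\[
p(x)=\sum_{|a|\geqslant1}p_a(\xi')\,x^a .
\]
We give the variable $p_a$ the weight $\sum\lambda_ia_i$. There are finitely many monomials in these variables below any given weight.

\begin{lemma}\label{nearby}
For every $N$ there is an $r$ such that, on a fixed ball, $y(\xi',\cdot)$ differs from its Taylor polynomial of degree $r$ by $O(\epsilon^N)$ in every $C^j$ norm. All monomials in the $p_a(\xi')$ of sufficiently large weight are $O(\epsilon^N)$.
\end{lemma}

\begin{proof}
Take $t=\theta\log(1/\epsilon)$, and use the Taylor polynomials of degree $k$ of $(x^t,y^t)$ as a chart at time $-t$. The leaf has uniformly bounded geometry, and it is exponentially close to $L$ in position and direction. So in this chart it is a graph whose derivatives of each order are at most $e^{o(t)}$. The piece that concerns us has size $e^{-ct+o(t)}$. There the graph is a polynomial of degree $r$ up to an error $O(e^{-crt/2})$.

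Undo the rescaling and apply \eqref{local} to the coordinates. For large $r$ and $k$, we find that $y(\xi',\cdot)$ is within $O(\epsilon^{N+1})$ of a polynomial of degree $r$. Interpolation with the uniform bounds on higher derivatives gives the first assertion. In particular $p_a=O(\epsilon^N)$ for $|a|>r+1$. By interpolation again, every $p_a$ is bounded by a constant times a fixed positive power of $\epsilon$. This gives the second assertion.
\end{proof}

Let $F=\sum F_\lambda$ be a formal series in the variables $p_a$, grouped by weight. Say that $F$ \emph{vanishes on the leaves} if for every $N$, all sufficiently long partial sums satisfy $\sum F_\lambda(p(\xi'))=O(\epsilon^N)$.

\begin{lemma}\label{separate}
If $F$ vanishes on the leaves, then for each $\lambda$ we have $F_\lambda(p(\xi'))=0$ for all $\xi'$ near $\xi$.
\end{lemma}

\begin{proof}
A homogeneous change of Darboux coordinates replaces $p_a$ by a polynomial of the same weight. Its coefficients are polynomials in finitely many coefficients of the change and its inverse. So the finite dimensional space $V_\lambda$ of germs at $v$ of functions on $L'$ given by polynomials of weight $\lambda$ is intrinsic.

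Choose homogeneous Darboux coordinates measurably over $SM$. At each point, the supremum of a polynomial of weight $\lambda$ on the unit stable ball is at most a constant times the norm of its coefficients. It is also at least a constant times the quotient norm of its germ in $V_\lambda$. Let $t\to\infty$ through times at which the backward orbit returns to a set where these constants, and the relevant jets of the chosen coordinates, are bounded. The chosen coordinates then differ from $(x^t,y^t)$ by a change with coefficients at most $e^{o(t)}$. In the chart $(x^t,y^t)$, a monomial of weight $\lambda$ is multiplied by $e^{\lambda t}$. So on the unit ball of $L'$ at time $-t$,
\[
\sup|F_\lambda(p)|\leqslant e^{-\lambda t+o(t)},
\]
with equality if the germ of $F_\lambda(p)$ is non-zero. This holds for any finite set of weights at once.

On this ball $\epsilon=O(e^{-ct})$. Suppose that $\lambda$ is the least weight with a non-zero germ. Then every partial sum that includes it has supremum $e^{-\lambda t+o(t)}$, which contradicts the hypothesis for $N>\lambda/c$.
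\end{proof}

\section{Relations among the jets of the leaves}\label{Relations}

\subsection{Leaf lines:}
For $w\in\cG$, consider the functionals on $k$-jets of functions at $w$ that depend only on the restriction of the function to the unstable leaf. The $m$-th tensor power of the determinant of this space is a continuous $\Gamma$-invariant line $\Lambda(w)$ in a natural bundle. We call these lines, for $k,m\geqslant1$, the \emph{unstable leaf lines}. Stable leaf lines are defined in the same way. The construction makes sense for any formal $d$-dimensional submanifold in place of the leaf.

For a graph $y=y(x)$, the functionals $f\mapsto\partial_x^a[f(x,y(x))]$ with $|a|\leqslant k$ form a basis. They give a generator $e$ of $\Lambda$ whose components are polynomials in the derivatives of $y$. For $m=1$, pairing with the wedge product of the monomials in $x$ gives a non-zero constant, and replacing one monomial by $y_i$ gives a derivative of $y_i$. So every polynomial in $y$ and its derivatives has the form $\langle\rho,e\rangle$, for some leaf line and some section $\rho$ of the dual bundle.

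\begin{definition}
A \emph{relation at $v$} for a leaf line $\Lambda$ is a formal section $\rho$ of the dual bundle such that $\rho|_{\Lambda(w)}=O(\dist(w,v)^N)$ for all $N$ as $w\to v$. A \emph{relation along $L$} is a polynomial germ $\rho$ such that $\rho|_{\Lambda(w)}=O(\dist(w,L)^N)$ for all $N$, locally uniformly along $L$. We denote these spaces by $I_v(\Lambda)$ and $I_L(\Lambda)$.
\end{definition}

The space $I_v$ is a submodule of a finitely generated $R_v$-module, so it is closed in the formal topology. Its images in the jet spaces form invariant measurable subbundles, and such subbundles split along the Oseledets decomposition. Hence for typical $v$ the module $I_v$ is \emph{graded}: it contains the homogeneous components of its elements.

\begin{lemma}\label{spread}
For typical $v\in L$, we have $I_v\cap\cP_L=I_L$, and this space is dense in $I_v$.
\end{lemma}

\begin{proof}
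To any finite order along $L$, a polynomial germ is a finite sum of its homogeneous components. So it suffices to show that a homogeneous $\rho\in I_v$ lies in $I_L$.

The $k$-jets of relations form a finite dimensional space. Hence there is a measurable function $C_k$ on $SM$ such that, at time $-t$,
\[
\bigl|\rho_{t,k}|_{\Lambda(w)}\bigr|\leqslant C_k(\varphi_{-t}v)\,\|j^k\rho\|\,\dist(w,v)^k .
\]
Let $w$ be at a small distance $\epsilon$ from a compact subset of $L$. By the ergodic theorem, there is a $t$ between $\theta\log(1/\epsilon)$ and $2\theta\log(1/\epsilon)$ for which $C_k(\varphi_{-t}v)$ is below a fixed bound. Then \eqref{local} gives $\rho|_{\Lambda(w)}=O(e^{(C'-ck)t})+O(\epsilon^N)$, with $C'$ independent of $k$. Now take $k$ large.
\end{proof}

\subsection{The Lie algebra:}
Define
\[
\fg_v=\{H\in R_v: X_H\text{ preserves }I_v(\Lambda)\text{ for all stable and unstable leaf lines }\Lambda\}.
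\]
This is a closed Lie algebra under the Poisson bracket. It contains the constants, and for typical $v$ it contains $\Delta_v$. So $\fg_v$ and all its closed ideals are graded. The family $\fg_v$ is equivariant under $\Gamma$ and $\iota$.

By Lemma~\ref{spread}, the subalgebra $\fg_L=\fg_v\cap\cP_L$ consists of the polynomial Hamiltonians that preserve all the $I_L(\Lambda)$. So it is the same for all typical $v\in L$, and it is dense in each of these $\fg_v$. In particular, it contains $\Delta_w$ for every typical $w\in L$.

\begin{proposition}\label{transitive}
For typical $v$ the algebra $\fg_v$ is transitive, that is, the vectors $X_H(v)$ with $H\in\fg_v$ span $T_v\cG$. Any two of these algebras are related by a formal symplectomorphism.
\end{proposition}

\begin{proof}
The fields $X_{\Delta_w}$, for typical $w\in L$, are tangent to $L$. Their span has maximal rank on an open subset of $L$, where it is a smooth subbundle. Let $w$ be a typical point of this subset. Then $X_{\Delta_w}|_L$ is a section of the subbundle with a non-degenerate zero at $w$. The derivative of a section at a zero takes values in the fiber, so the rank is $d$.

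The flow of $X_{\Delta_w}$ is a dilation in the coordinates of $w$. It acts on germs along $L$, preserves $\omega$ and $\fg_L$, and in negative time contracts $L$ to $w$. So the group generated by all these flows has an open orbit in $L$, and then acts transitively on $L$. It follows that the values of $\fg_v$ at $v$ contain $E^u$, and that the algebras at typical points of $L$ are isomorphic. The same holds for stable leaves. Finally, any two typical points are joined by a chain of three leaves with typical corners.
\end{proof}

An \emph{intrinsic tensor} is a rule that assigns to each pair isomorphic to $(\fg_v,\omega)$ a formal section of a natural bundle, invariant under the Lie algebra, in a way that commutes with isomorphisms. This includes connections.

\begin{proposition}\label{intrinsic}
An intrinsic tensor is, at almost every point, the Taylor series of a single smooth $\Gamma$-invariant section on $\cG$.
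\end{proposition}

\begin{proof}
For any $u\in L$, typical or not, apply the rule to the closure of $\fg_L$ in $R_u$, and call the result $T_u$. The transitive group in the previous proof permutes the $T_u$. Hence the $k$-jet of $T_u$ at $u$ depends smoothly on $u\in L$. The same is true on stable leaves, so by Lemma~\ref{regularity} these jets form smooth sections on $\cG$.

Each $T_u$ is transported by the flows of the $X_{\Delta_w}$, and has zero Lie derivative along them. So the derivative of the $k$-jet along $L$ is the one prescribed by the $(k+1)$-jet. This also holds along stable leaves, and hence in all directions. Thus the sections are the successive jets of one section.
\end{proof}

\subsection{Relations on one leaf:}
The kernel will give us relations that hold only on the stable leaf of $v$. We need to know that they extend off this leaf.

\begin{proposition}\label{one-sided}
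Let $v$ be typical, with stable leaf $L'$, and let $\fj\subset R_v$ be the ideal of $L'$. Let $\Lambda$ be an unstable leaf line. Suppose that $\rho$ is a formal section with $\rho|_{\Lambda(w)}=O(\dist(w,v)^N)$ for all $N$ as $w\to v$ in $L'$. Then $\rho$ is congruent modulo $\fj$ to an element of $I_v(\Lambda)$.
\end{proposition}

\begin{proof}
Fix an unstable leaf $L=L(\xi)$, and the coordinates $(x,y)$ of one typical point of it. It suffices to prove the statement at $v=(x_0,0)$ for almost every $x_0$.

Fix $N$. Consider germs at $\xi$ of bounded functions of $\xi'$, modulo those that are $O(\epsilon^N)$. Let $\cA$ be the unital algebra of such germs generated by the $p_a$. By Lemma~\ref{nearby}, $\cA$ is finite dimensional, and the graph $y(\xi',x)$ is given by elements of $\cA[x]$ with nilpotent coefficients. Substituting them for $y$ makes $\cC=\cA[[x-x_0]]$ a module over $R_v=\R[[x-x_0,y]]$. The pairing with the generator $e$ of $\Lambda$ gives an $R_v$-linear map
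\[
\Phi_N:\{\text{formal sections at }v\}\longrightarrow\cC,\qquad\Phi_N(\rho)=\langle\rho,e\rangle .
\]

This map kills sections of high degree in $y$. As a map of $\R[[x-x_0]]$-modules, it is therefore given by a finite matrix. The entries are polynomials in $x$ that do not depend on $x_0$. For almost every $x_0$ and every $N$, the rank of this matrix is constant near $x_0$. Then the cokernel $Q$ of $\Phi_N$ is free over $\R[[x-x_0]]$.

Since $y$ acts nilpotently, $Q$ is zero or a Cohen-Macaulay $R_v$-module of dimension $d$. The leaf $L'$ is transverse to $L$, so $\fj$ is generated by the $d$ components of $x-x_0-\psi(y)$, with $\psi(0)=0$. They form a system of parameters for $Q$, and hence a regular sequence on $Q$. The exact sequence of Koszul homology gives
\begin{equation}\label{Tor}
\im\Phi_N\cap\fj\,\cC=\fj\,\im\Phi_N .
\end{equation}

By the implicit function theorem $\cC/\fj\,\cC=\cA$, and the quotient map is evaluation at the point $L(\xi')\cap L'$. So the hypothesis says that $\Phi_N(\rho)\in\fj\,\cC$. By \eqref{Tor}, some element of $\ker\Phi_N$ is congruent to $\rho$ modulo $\fj$. As $N$ grows, these elements form a decreasing sequence of non-empty cosets of closed submodules. By linear compactness the cosets have a common element $\rho'$. For every $N$ it satisfies $\langle\rho',e\rangle=O(\epsilon^N+|x-x_0|^N)$, so $\rho'\in I_v$.
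\end{proof}

\section{Functions in the span of the kernel}\label{Kernel}

\begin{proposition}\label{products}
Let $v=(\xi,\eta_0)$ be typical. Let $\fa_1,\dots,\fa_k$ be closed ideals of $\fg_v\otimes\C$, not necessarily distinct, with $\{\fa_i,\fa_j\}=0$ for $i\neq j$. If $H_i\in\fa_i$ are homogeneous, then the restriction of $H_1\cdots H_k$ to $L(\xi)$ lies in $\cS(\xi,B,Y)$ for all $B$ and $Y$.
\end{proposition}

For $k=1$ this applies to every homogeneous element of $\fg_v\otimes\C$.

\begin{proof}
Let $m$ be a complex measure on $Y$ that annihilates $\cS$. By the Hahn-Banach theorem, it suffices to show that $\int H_1\cdots H_k\,dm=0$.

\emph{Step 1: expanding the kernel.} Use the coordinates of $v$, and identify $\eta\in L$ with $x(\eta)$. The stable leaf through $\eta$ is formally a graph $x=\nabla\psi_\eta(y)$, with $\psi_\eta(0)=0$. Let $\Psi(p,\eta)$ be the critical value of
\[
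p(x)+\psi_\eta(y)-x\cdot y
\]
near $(x,y)=(\eta,0)$. This is a formal series in the $p_a$, with coefficients continuous in $\eta$. The critical point is the intersection of the graph $y=\nabla p$ with $L'(\eta)$. The critical value is the integral of $y\cdot dx$ around the quadrilateral bounded by this graph and the leaves $L$, $L'(\eta_0)$, $L'(\eta)$.

By \eqref{area} and Lemma~\ref{nearby}, the function
\[
\frac{\Theta(\xi',\eta)\,\Theta(\xi,\eta_0)}{\Theta(\xi,\eta)\,\Theta(\xi',\eta_0)}
\]
therefore has the asymptotic expansion $\exp(s\Psi(p(\xi'),\eta))$, to all orders in $\epsilon$ and uniformly on $Y$, where $s=\pm\delta$. So the series
\[
F(p)=\int e^{s\Psi(p,\eta)}\,dm(\eta)
\]
vanishes on the leaves.

\emph{Step 2: deforming the leaf.} By Lemma~\ref{separate}, each $F_\lambda$ is a polynomial in the jets of the unstable leaves that vanishes on $L'(\eta_0)$ near $v$. Apply Proposition~\ref{one-sided} to its real and imaginary parts. We obtain a complex relation $\rho_\lambda$ at $v$ such that $\langle\rho_\lambda,e\rangle=F_\lambda(p)$ at $x=0$, for any formal graph $y=\nabla p$.

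Work over the ring $\C[t_1,\dots,t_k]/(t_1^2,\dots,t_k^2)$, and put $g=\prod_i\exp(t_iX_{H_i})$. Then $gL$ is a graph $y=\nabla\widehat p$, where $\widehat p$ is a polynomial in $x$ with nilpotent coefficients and $\widehat p(0)=0$. Every relation annihilates the line $\Lambda$ of the formal submanifold $L$, and $g$ preserves the relations. So $\rho_\lambda$ annihilates the line of $gL$. This gives $F_\lambda(\widehat p\,)=0$ for all $\lambda$, and hence
\begin{equation}\label{deformed}
\int e^{s\Psi(\widehat p,\eta)}\,dm(\eta)=0 .
\end{equation}

\emph{Step 3: computing the action.} Lift $L$ to a Legendrian submanifold of $SX$, and lift each $L'(\eta)$ to the Legendrian that meets it. Lift $X_H$ to the contact field on which $\alpha$ takes the value $\pm H$. This field is tangent to the lift of any Lagrangian on which $H$ vanishes. Up to a fixed sign and an additive constant independent of $\eta$, the quantity $\Psi(\widehat p,\eta)$ is the flow time between the lifts of $gL$ and of $L'(\eta)$.

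Let $w=(\xi,\eta)$ be typical. Using the weights at $w$, write
\[
H_i=H_i^++H_i(w)+H_i^-,
\]
where $H_i^+$ is the sum of the components of positive weight. Then $H_i^+$ vanishes on $L'(\eta)$ and $H_i^-$ vanishes on $L$. The closure of $\fa_i\cap(\cP_L\otimes\C)$ in $R_w\otimes\C$ is an ideal of $\fg_w\otimes\C$, so it is graded. Thus the three pieces of $H_i$ commute with those of $H_j$ for $j\neq i$. Since $t_i^2=0$, the lift of $g$ factors as
\[
g^+\circ\varphi_{\pm\sum t_iH_i(w)}\circ g^- .
\]
Here $g^-$ preserves the lift of $L$, while $g^+$ preserves the lift of $L'(\eta)$ and commutes with the flow. Therefore
\[
\Psi(\widehat p,\eta)=\pm\sum_it_iH_i(\eta)+\text{const}.
\]
By continuity this holds for all $\eta\in L$. Substitute it in \eqref{deformed}, cancel the constant factor, and take the coefficient of $t_1\cdots t_k$.
\end{proof}

\section{Large Lie algebras}\label{Infinite}

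Let $\fl=\fg_v/\R$, which we regard as a closed transitive Lie algebra of formal vector fields. Let $\fh\subset\fl$ be the subalgebra of fields vanishing at $v$. By transitivity, an $\fl$-invariant space of formal tensors that all vanish at $v$ is zero. One of the following cases holds, and by Proposition~\ref{transitive} it holds for all typical $v$.

\begin{enumerate}
\item[(I)] $\fg_v$ has an abelian ideal containing a non-constant function.
\item[(II)] $\fl$ is infinite dimensional and has no non-zero abelian ideal.
\item[(III)] $\fl$ has a non-zero abelian ideal, but (I) fails.
\item[(IV)] $\fl$ is finite dimensional and semisimple.
\end{enumerate}

\begin{proposition}\label{caseI}
In case \textup{(I)} there is an oscillating point.
\end{proposition}

\begin{proof}
We may take the ideal closed, and hence graded. By transitivity it contains a function with non-zero differential, and so a homogeneous one, $q$. The weight of $q$ is non-zero. Replacing $v$ by $\iota v$ if necessary, we may assume that it is positive. Then $q|_L$ is a non-constant real polynomial. By Proposition~\ref{products} all its powers lie in $\cS$, and so does $e^{i\tau q}$.
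\end{proof}

For case (II) we need the structure theory of Cartan and Guillemin. See \cite{Gui1} for the first part, and \cite{Gui2}, \cite{Rud} for the second.

\begin{theorem}\label{Cartan}
\textup{(1)} The closed ideals of a closed transitive Lie algebra of complex formal vector fields satisfy the descending chain condition. A non-abelian minimal closed ideal is isomorphic to $\fs\,\widehat\otimes\,\C[[u_1,\dots,u_r]]$, with $r\geqslant0$ and $\fs$ a simple linearly compact Lie algebra. Its centroid is $\C[[u_1,\dots,u_r]]$.

\textup{(2)} If $\fs$ is infinite dimensional, it is the algebra of all, of divergence free, of Hamiltonian, or of contact formal vector fields in finitely many variables. The fields vanishing at the origin form its unique maximal open subalgebra. Its continuous derivations are given by formal vector fields that normalize it.
\end{theorem}

\begin{proposition}\label{caseII}
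In case \textup{(II)} there is an oscillating point.
\end{proposition}

\begin{proof}
We complexify $\fg_v$, $\fl$, $\fh$ and $R_v$ without changing the notation. There is still no non-zero abelian ideal $\fa$, since otherwise $\fa\cap\overline{\fa}$ or $\fa+\overline{\fa}$ would give a real one. If all minimal closed ideals were finite dimensional, then by the chain condition a finite sum of them would have zero centralizer, and $\fl$ would be finite dimensional. So there is an infinite dimensional minimal closed ideal $J$. Let $\widehat J\subset\fg_v$ be its preimage.

\emph{Step 1: an algebra of functions.} We claim that there are a power series ring $O\neq\C$, an $O$-module $E$, compatible actions of $\fl$ on both, and a continuous equivariant surjection $\pi:E\to J$, such that no non-zero proper ideal of $O$ is $\fl$-invariant.

If $r\geqslant1$ in Theorem~\ref{Cartan}, take $O$ to be the centroid and $E=J$. The last property is the minimality of $J$. If $r=0$, take $O$ to be the ring on which $J=\fs$ acts. In the four cases, let $E$ consist of the vector fields, the bivector fields, the multiples of the Poisson bivector by functions, and the contact Hamiltonians. The map $\pi$ is the identity in the first case, the divergence in the next two, and the contact field in the last.

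Let $\fm$ be the maximal ideal of $O$. The set of $q\in O$ with $\pi(qE)\subset\fh$ is a proper $\fh$-invariant ideal, and by continuity it contains some power $\fm^k$. Its radical $\fm$ is then also $\fh$-invariant. By transitivity, $R_v$ is the $\fl$-module coinduced from the trivial $\fh$-module. So $O\to O/\fm$ lifts to an equivariant homomorphism of algebras $O\to R_v$. The kernel is an invariant ideal, so it is zero. We regard $O$ as a subalgebra of $R_v$. It is closed and $\fl$-invariant, hence graded, and $E$ is graded too.

As in Proposition~\ref{caseI}, after possibly replacing $v$ by $\iota v$, there is a homogeneous $q\in O$ of weight $\lambda>0$ with $q|_L$ non-constant. If $J=\overline J$, then $O$ is invariant under conjugation. Indeed, it is either the centroid of $J$ or the module coinduced from the unique maximal open subalgebra. In that case we take $q$ real.

\emph{Step 2: a differential operator.} For $q_1,\dots,q_k\in O$ and $f\in E$, consider the formal vector field
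\[
\sum_{P\subset\{1,\dots,k\}}(-1)^{|P|}\Bigl(\prod_{i\notin P}q_i\Bigr)\,\pi\Bigl(f\prod_{i\in P}q_i\Bigr).
\]
Its value at $v$ is that of $\pi(f\prod_i(q_i(v)-q_i))$, which is zero. These fields span an $\fl$-invariant space, so they all vanish identically.

Some element of $\widehat J$ is non-constant on $L$. Otherwise the values of $J$ at $v$ would lie in the Lagrangian space $E^u$. Then $\{\widehat J,\widehat J\}$ would vanish at $v$, and $J$ would be abelian. So there is a homogeneous $H_0\in\widehat J$ of weight $\lambda'>0$ with $H_0|_L\neq0$. Write $X_{H_0}=\pi(f)$ with $f$ homogeneous. Let $H_j$ be the Hamiltonian of $\pi(q^jf)$ that is homogeneous of weight $\lambda'+j\lambda$, and put
\[
G_j=dH_j(X_{\Delta_v})=(\lambda'+j\lambda)H_j\in\widehat J .
\]
Take all $q_i=q$ in the vanishing above, replace $f$ by $q^jf$, and pair with $X_{\Delta_v}$ using $\omega$. This gives
\[
\sum_{l=0}^k(-1)^l\binom kl q^{k-l}G_{j+l}=0\qquad\text{for all }j\geqslant0 .
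\]
Define a linear map $\cD$ on $\C[z]$ by $\cD(z^j)=G_j|_L$. The identity says that for each $x\in L$, the functional $a\mapsto(\cD a)(x)$ kills all multiples of $(z-q(x))^k$. By Taylor's formula,
\[
\cD a=\sum_{l<k}b_l\,a^{(l)}(q),
\]
where the $b_l$ are polynomials on $L$ and $b_0=G_0|_L\neq0$. This formula extends $\cD$ continuously to entire functions $a$. Let $l$ be the largest index with $b_l\neq0$.

\emph{Step 3: oscillation.} If $J=\overline J$, then $q$ is real. By Proposition~\ref{products}, the space $\cS$ contains
\[
(i\tau)^{-l}\,\cD(e^{i\tau z})=e^{i\tau q}\bigl(b_l+o(1)\bigr).
\]

If $J\neq\overline J$, these two minimal ideals commute. So the Poisson brackets between $\widehat J$ and its conjugate are constants. Since $[J,J]$ is dense in $J$, the Jacobi identity shows that the constants are zero. Proposition~\ref{products} for these two ideals shows that $\cS$ contains
\[
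(i\tau)^{-2l}\,\cD(e^{i\tau z})\,\overline{\cD(e^{-i\tau z})}=e^{i\tau(q+\bar q)}\bigl(|b_l|^2+o(1)\bigr).
\]
We may assume that $q+\bar q$ is non-constant on $L$, by multiplying $q$ by $i$ at the start if necessary.
\end{proof}

\section{Small Lie algebras}\label{Finite}

In the remaining cases, Proposition~\ref{intrinsic} provides smooth invariant structures on $\cG$. We begin with two restrictions on such structures. Both use the standard fact that a continuous $\Gamma$-invariant subbundle of $T\cG$ is the direct sum of its intersections with $E^u$ and $E^s$.

\subsection{Smooth invariant structures:}
The integration by parts in the next lemma is of the kind used in \cite{BFL}.

\begin{lemma}\label{two-forms}
Let $\omega'$ be a smooth closed $\Gamma$-invariant $2$-form on $\cG$ with $\iota^*\omega'=-\omega'$. If the endomorphism $\omega^{-1}\omega'$ is semisimple, then $\omega'$ is zero or non-degenerate.
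\end{lemma}

\begin{proof}
By ergodicity, the characteristic polynomial of $\omega^{-1}\omega'$ is constant. So $\ker\omega'$ is an invariant symplectic subbundle. If $d=2$ and it is non-zero and proper, it meets $E^u$ in a line field. But $E^u|_\Sigma\cong TS^2$ has no line field.

If $d\geqslant3$, then $H^2(SM;\R)=H^2(M;\R)$, and the flip acts trivially on this group. So on $SM$ we have $\omega'=d\beta$. Write $(\omega+t\omega')^d=P(t)\,\omega^d$. Let $a$ be the mean value of $\beta$ on the generator of the flow, and let $V=\int\alpha\wedge\omega^d$. Then
\[
\int_{SM}(\alpha+t\beta)\wedge(\omega+t\omega')^d=(1+at)P(t)V .
\]
By Stokes' theorem, the derivative of the left hand side is
\[
(d+1)\int_{SM}\beta\wedge(\omega+t\omega')^d=(d+1)\,aP(t)V .
\]
It follows that $P(t)=(1+at)^d$. Since $P(t)^2=\det(1+t\omega^{-1}\omega')$, we get $\omega'=a\omega$.
\end{proof}

\begin{lemma}\label{Lagrangian}
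A smooth $\Gamma$-invariant Lagrangian foliation $\mathcal F$ of $\cG$ is the stable or the unstable foliation.
\end{lemma}

\begin{proof}
Suppose that $T\mathcal F\cap E^u$ and $T\mathcal F\cap E^s$ are both non-zero. They are smooth and integrable along unstable and stable leaves respectively, and so define foliations $\mathcal F^u$ and $\mathcal F^s$. Inside a plaque of $\mathcal F$ these are transverse and have complementary dimensions. So if a plaque contains nearby points $(\xi,\eta')$ and $(\xi',\eta)$, it contains the other two corners of their rectangle. The area \eqref{area} of the rectangle is zero, because the plaque is Lagrangian.

Let $(\xi,\eta_s)$ be a path in $\mathcal F^u$, and let $(\xi_t,\eta)$, $0\leqslant t\leqslant1$, be an embedded path in $\mathcal F^s$, both starting at $(\xi,\eta)$. As long as the two arcs in $\partial X$ are disjoint, their product is a compact rectangle in $\cG$. Subdividing it and applying the previous paragraph to one small rectangle after another gives
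\[
(\xi\mid\eta)+(\xi_t\mid\eta_s)=(\xi\mid\eta_s)+(\xi_t\mid\eta).
\]
The path $\eta_s$ never reaches the arc $\{\xi_t\}$, since at a first meeting exactly one term would become infinite. The leaves of $\mathcal F^u$ are unbounded in the unstable leaves, because the flow expands them. So $\eta_s$ can be taken arbitrarily close to $\xi$. For $t=1$ the term $(\xi\mid\eta_s)$ is then unbounded while the other three are bounded, a contradiction.
\end{proof}

\subsection{The Heisenberg case:}

\begin{proposition}\label{caseIII}
Case \textup{(III)} does not occur.
\end{proposition}

\begin{proof}
Consider the ideals $\fa$ of $\fg_v$ with $\{\fa,\fa\}\subset\R\subset\fa$. By assumption one of them is larger than $\R$. The center of any such $\fa$ is an abelian ideal, so it is $\R$. Hence $f\mapsto X_f(v)$ identifies $\fa/\R$ with a symplectic subspace of $T_v\cG$.

If $\fa'$ is another such ideal, let $\fa''$ be the centralizer of $\fa\cap\fa'$ in $\fa'$. Then $\fa+\fa'=\fa+\fa''$ and $\{\fa,\fa''\}\subset\fa\cap\fa''=\R$. So the class of these ideals is closed under sums, and it has a largest member $\fa$. Choose $f_i,g_i\in\fa$ that give a symplectic basis of $\fa/\R$. The form $\omega'=\sum df_i\wedge dg_i$ is a closed intrinsic tensor, it changes sign with $\omega$, and $\omega^{-1}\omega'$ is a non-zero projection. By Proposition~\ref{intrinsic} and Lemma~\ref{two-forms}, $\omega'=\omega$.

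So the $f_i,g_i$ are formal Darboux coordinates, well defined up to affine changes. They define an intrinsic flat torsion free connection for which $\omega$ is parallel. By Proposition~\ref{intrinsic}, there is a smooth $\Gamma$-invariant connection on $\cG$ with these properties.

We finish with an argument of Goldman and Hirsch \cite{Gol-Hir}. Since $\cG$ is simply connected, there is a developing map $(f,g):\cG\to\R^{2d}$. On $SX$ we can write
\[
\alpha=dz+\tfrac12\sum(f_i\,dg_i-g_i\,df_i).
\]
The map $(f,g,z):SX\to\R^{2d+1}$ is equivariant for an affine action of $\Gamma$ that preserves the standard volume form. This form defines a closed $(2d+1)$-form on $(X\times\R^{2d+1})/\Gamma$. That space is homotopy equivalent to $M$ and $2d+1>n$, so the form is exact. But its pull-back to $SM$ is a non-zero multiple of the volume form $\alpha\wedge\omega^d$, a contradiction.
\end{proof}

\subsection{The semisimple case:}

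\begin{proposition}\label{caseIV}
In case \textup{(IV)}, $M$ is locally symmetric.
\end{proposition}

\begin{proof}
Identify $\fl$ with $\{\fg_v,\fg_v\}$. Evaluation at $v$ is the Killing pairing with an element $z\in\fl$. Then $\omega(a,b)=\pm\langle z,[a,b]\rangle$, and $\fh$ is the centralizer of $z$. The field $X_{\Delta_v}\in\fh$ is a semisimple element of $\fl$. Its centralizer lies in $\fh$, because it has no zero weight on $T=\fl/\fh$. So $z$ lies in the center of this centralizer, and is therefore semisimple.

Write $z=z_h+z_e$ for its hyperbolic and elliptic parts, and identify $T$ with $[z,\fl]$. The endomorphisms $\ad z$ and $\ad z_h$ of $T$ are intrinsic tensors. So are the closed form $\omega'(a,b)=\langle z_h,[a,b]\rangle$ and the canonical connection of the reductive decomposition $\fl=\fh\oplus T$. By Proposition~\ref{intrinsic}, they are smooth on $\cG$. The form $\omega'$ changes sign with $\omega$, and $\omega^{-1}\omega'=\pm(\ad z)^{-1}\ad z_h$ is semisimple. By Lemma~\ref{two-forms}, $\ad z_h$ is invertible or zero on $T$.

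Suppose that it is invertible. The sums $T^\pm$ of its positive and of its negative eigenspaces are Lagrangian. They are integrable because $\fh+T^\pm$ are subalgebras. By Lemma~\ref{Lagrangian} they are $E^u$ and $E^s$, which are therefore smooth. So $M$ is locally symmetric by Theorem~\ref{smooth-splitting}.

It remains to exclude the second possibility. Since $T$ generates $\fl$, in this case $z$ is elliptic. The endomorphism $\mathbf J=\ad z\,(-(\ad z)^2)^{-1/2}$ is then a smooth invariant almost complex structure preserving $\omega$. It preserves $E^u$ and $E^s$, so $d=2k$ is even. The form $\omega$ gives a non-degenerate sesquilinear pairing between $E^u$ and $E^s$, so they are isomorphic as complex bundles. On the sphere $\Sigma$ we get
\begin{equation}\label{Chern}
c_k(T\cG)=2c_k(E^u)\neq0,
\end{equation}
since $c_k(E^u)$ is the Euler class of $S^{2k}$ up to sign.

The canonical connection has parallel torsion and curvature, and $\omega$ and $\mathbf J$ are parallel. As $\cG$ is simply connected, there is a developing map from $\cG$ to the adjoint orbit of $z$ that preserves these tensors \cite[Chapter VI, \S\S6--7]{Kob-Nom}. The adjoint orbit retracts onto the orbit of $z$ under a maximal compact subgroup whose Lie algebra contains $z$. The Killing form is non-degenerate on $T$, and $E^u$ and $E^s$ are isotropic for it because of their weights. So it has signature $(d,d)$, and the compact orbit has dimension $d$.

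The form $\omega$ is symplectic on the compact orbit. Hence $[\omega]^k$ spans the real cohomology of the adjoint orbit in degree $d$. It follows that $c_k(T\cG)$ is a multiple of $[\omega]^k$, which vanishes on the Lagrangian sphere $\Sigma$. This contradicts \eqref{Chern}.
\end{proof}

\section{Singularity of the harmonic measure}\label{Conclusion}

\subsection{Proof of Theorem~\ref{oscillation}:}
In cases (I) and (II) there is an oscillating point, by Propositions~\ref{caseI} and~\ref{caseII}. Case (III) is excluded by Proposition~\ref{caseIII}. In case (IV) there is an oscillating point by Proposition~\ref{caseIV} and Lemma~\ref{symmetric-case}. The theorem follows from Lemma~\ref{one-point}. \qed

\subsection{Proof of Theorem~\ref{singular}:}
By Lemma~\ref{examples}, the group $\Gamma$ carries a wall measure. Proposition~\ref{reduction} shows that $\nu$ is singular with respect to the Patterson-Sullivan measure, and Theorem~\ref{Green} gives $h(\mu)<\delta\,\ell(\mu)$. \qed

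\subsection{Concluding remarks:}
The proof gives the conclusion of Theorem~\ref{singular} for every $\Gamma$ that carries a wall measure. It does not settle the conjecture for all closed negatively curved manifolds. For instance, we have no wall measure for complex or quaternionic hyperbolic lattices. Since Theorem~\ref{oscillation} is unconditional, only the argument of Section~\ref{Walls} would have to be replaced. Nor do we compare $\nu$ with the visual measure in variable curvature. The kernel for that measure is a holonomy Jacobian rather than the exponential of an area, and Proposition~\ref{products} does not apply to it.

\end{document}
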